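\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\gp{\operatorname{gp}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\E{\operatorname{E}}
\def\St{\operatorname{St}}
\def\Spec{\operatorname{Spec}}
\def\Lie{\operatorname{Lie}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cc{{\mathfrak c}}
\def\mm{{\mathfrak m}}
\def\J{{\mathcal J}}
\def\O{{\mathcal O}}
\def\K{{\mathcal K}}
\def\bu{\bullet}
\let\epsilon=\varepsilon

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Linear groups over monoid rings]
{Linear groups over monoid rings:\\ nilpotence in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14M25, 19B14, 19C09, 19D50, 20G35}

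\begin{abstract}
Let $G$ be a Chevalley group, or more generally a totally isotropic reductive linear group, and let $R$ be an arbitrary commutative ring. We show that, in the limit over the dilations of a monoid $M$, the functor $G$ carries free simplicial resolutions of $R[M]$ to resolutions of the group $G(R[M])$. No regularity, stability range or bound on the degree is involved. Hence nilpotence of dilations on the homology of any one of these groups reduces to the case of free monoids. We deduce unstable nilpotence for $K_1$ and $K_2$ beyond type $\mathsf A$, and a proof of Gubeladze's nilpotence conjecture for all higher $K$-groups which uses neither cyclic homology nor cdh descent. The main tool is a Birkhoff type factorization along a hyperplane cutting the cone of $M$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $M$ be a commutative, cancellative, torsion free monoid without nontrivial units. An integer $c\ge2$ acts on a monoid ring $R[M]$ through the \emph{dilation} $m\mapsto m^c$. Gubeladze's nilpotence conjecture predicts that, for $R$ regular, iterated dilations push every element of $K_i(R[M])$ into $K_i(R)$. It was proved by Gubeladze for fields of characteristic $0$ \cite{G3}, and in general by Corti\~nas, Haesemeyer, Walker and Weibel \cite{C1,C2,C3}. These proofs compare $K$-theory with cyclic or topological cyclic homology, so they apply to the stable groups only.

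In \cite{G4} Gubeladze worked with matrices of a fixed size $r$. He obtained nilpotence for the unstable groups $K_{1,r}$ and $K_{2,r}$, when $R$ is regular and $r$ is large compared with $\dim R$. He also expressed the view that no argument of this kind could reach the higher $K$-groups.

We give such an argument. It shows that nilpotence comes from a property of the individual groups $G(R[M])$ which holds in all degrees, in every rank, and over every ring: after dilation, these groups are assembled from the points of $G$ over polynomial rings.

\begin{theorem}\label{MAIN}
Let $k$ be a noetherian ring and $G$ a totally isotropic reductive $k$-group which is a closed subgroup of a general linear group. Let $R$ be any commutative $k$-algebra, $M$ a monoid as above, and $\cc=(c_1,c_2,\ldots)$ a sequence of integers $\ge2$. Put $A=R[M^\cc]$. Then:
\begin{itemize}
\item[(a)] The group $G(A)$ is generated by its subgroups $G(R[F])$, where $F$ runs over the free submonoids of $M^\cc$.
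\item[(b)] For every free simplicial resolution $P_\bu\to A$ of the $R$-algebra $A$, the map
$$
G(P_\bu)\to G(A)
$$
is a weak equivalence from a simplicial group to a discrete group.
\end{itemize}
\end{theorem}

Here:

\smallskip$\centerdot$ $M^\cc=\bigcup_jM/(c_1\cdots c_j)\subset\QQ\otimes\gp(M)$, so that $A$ is the limit of $R[M]$ along the dilations by $c_1,c_2,\ldots$;

\smallskip$\centerdot$ \emph{totally isotropic} means that, Zariski locally, every simple factor of the adjoint group contains $\mathbb G_m$. All Chevalley--Demazure groups over $k=\ZZ$ qualify, including $\GL_r$ and $\SL_2$;

\smallskip$\centerdot$ a free resolution is a simplicial resolution by polynomial $R$-algebras; see Section \ref{resolutions}.

\smallskip
Thus toric singularities create no obstruction to nilpotence, in any degree, beyond those already present for affine spaces:

\begin{corollary}\label{homology}
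Keep the above notation. Fix $q\ge0$, and take homology with coefficients in any fixed abelian group.
\begin{itemize}
\item[(a)] Suppose $H_i(G(R))=H_i(G(R[F^\cc]))$ for $i\le q$ and all finitely generated free monoids $F$. Then $H_i(G(R))=H_i(G(A))$ for $i\le q$.
\item[(b)] Let $G\to G'$ be a homomorphism of groups as in the theorem. Suppose $H_i(G(B))\to H_i(G'(B))$ is bijective for $i<q$ and surjective for $i=q$ whenever $B$ is a polynomial $R$-algebra. Then the same holds for $B=A$.
\end{itemize}
\end{corollary}

For the monoids $M^\cc$, part (b) carries out in homology the reduction of stabilization questions to polynomial rings that is proposed in \cite[\S1]{G5}. Combining the theorem with known results on polynomial rings, we get

\begin{corollary}\label{Ktheory}
Let $A=R[M^\cc]$.
\begin{itemize}
\item[(a)] If $R$ is regular then $K_i(A)=K_i(R)$ for all $i\ge1$.
\item[(b)] Let $R$ be a regular domain containing a field and $G$ a reductive linear $R$-group of isotropic rank $\ge2$. Alternatively, let $R$ be a Dedekind domain and $G$ a simple simply connected Chevalley group of rank $\ge2$. Then $G(A)=G(R)\E(A)$, where $\E$ denotes the elementary subgroup.
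\item[(c)] Let $R$ be a regular domain containing a field. Let $\Psi=\mathsf A_l$ with $l\ge4$, or $\Psi=\mathsf D_l$ with $l\ge7$ and $\frac12\in R$. Then $K_2(\Psi,A)=K_2(\Psi,R)$.
\end{itemize}
\end{corollary}

Part (a) is known \cite{C3}; only the proof is new. Parts (b) and (c) extend \cite[Theorem 1.1(a,b)]{G4} to other groups, with no condition on $\dim R$. The same proof recovers those two statements of \cite{G4} from the theorems of Suslin \cite{Su} and Tulenbaev \cite{T}.

\begin{remark}
Dilations cannot be omitted. There is a field $R$ and a monoid $M$ of rank $2$ with $SK_1(R[M])\ne0$ \cite[Remark 2.5]{G4}. In that case $\SL_r(P_0)\to\SL_r(R[M])$ is not surjective for large $r$.
\end{remark}

\begin{remark}
The theorem does not assert homotopy invariance of unstable homology over polynomial rings, which can fail. It should also be distinguished from the observation of Bhatt and Lurie that connective $K$-theory is left Kan extended from \emph{smooth} algebras \cite[Appendix A]{EH}. That holds for all rings, whereas the point here is that polynomial algebras suffice.
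\end{remark}

The proof draws on earlier ideas as follows. Measuring $G(A)$ against $G(P_\bu)$ goes back to the definitions of higher $K$-groups by Gersten, Swan and Keune \cite{Ge,Ke}. Our key fact, Theorem \ref{SEP}, is modelled on the `almost separation' of elementary matrices due to Mushkudiani \cite{Mu} and Gubeladze \cite[Theorem 6.1]{G4}. We replace their commutator computations by the classical Birkhoff (Wiener--Hopf) factorization, and kill the resulting obstruction by Gubeladze's pyramidal descent \cite{G1,Sw}. Finally, \cite[Theorem 6.4]{G4} passes from $K_1$ to $K_2$ by covering a monoid with a free one. Our induction on the degree iterates this step along a simplicial resolution. The iteration is possible because the inductive hypothesis concerns monoids of all ranks at once.

\subsection{Organization of the paper}
Sections \ref{background} and \ref{monoids} collect the background on torsors, resolutions and monoids. The separation theorem is stated in Section \ref{separation}. In Section \ref{induction} we derive Theorem \ref{MAIN} and its corollaries from it. Section \ref{descent} proves a triviality criterion for torsors over monoid rings, and Section \ref{sepproof} uses this criterion to prove the separation theorem.

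\section{Background on groups and resolutions}\label{background}

From now on $k$ and $G$ are as in Theorem \ref{MAIN}, and rings are commutative $k$-algebras. We fix a closed embedding $G\subset\SL_\nu$.

\subsection{Torsors}
A \emph{torsor} means a $G$-torsor; it is smooth and affine over its base. Apart from being a smooth closed subgroup of $\SL_\nu$, the group $G$ enters only through the second assertion of the next theorem. For $\GL_r$ it is the affine Horrocks theorem of Quillen and Suslin \cite{Q2}.

\begin{theorem}[{\cite[Theorem 4.2]{CF}}]\label{Horrocks}
For any ring $R$, a torsor over $\mathbb P^1_R$ which is trivial along the section at infinity is trivial over $\mathbb A^1_R$. In particular, a torsor over $R[t]$ which is trivial over $R[t,t^{-1}]$ is trivial.
\end{theorem}

We use two standard kinds of patching \cite{Fe,MB}.

\smallskip$\centerdot$ \emph{Milnor patching.} Let $B=B_1\times_{B_{12}}B_2$ with $B_1\to B_{12}$ surjective. A torsor over $B$ is the same as a pair of torsors over $B_1$ and $B_2$ with an isomorphism over $B_{12}$.

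\smallskip$\centerdot$ \emph{Formal patching.} Let $B$ be noetherian, $s\in B$ a nonzerodivisor, and $C$ the $s$-adic completion of $B$. Then $B=C\times_{C_s}B_s$, and a torsor over $B$ is the same as a pair of torsors over $C$ and $B_s$ with an isomorphism over $C_s$. In particular, each $\gamma\in G(C_s)$ glues two trivial torsors to a torsor over $B$, and the latter is trivial if and only if $\gamma\in G(C)\,G(B_s)$.

\subsection{Resolutions}\label{resolutions}
Fix a ring $R$. A \emph{resolution} of an $R$-algebra $A$ is an augmented simplicial $R$-algebra $Q_\bu\to A$ with $\pi_0Q_\bu=A$ and $\pi_jQ_\bu=0$ for $j>0$. It is \emph{free} if the $Q_j$ are polynomial algebras on sets of variables that are preserved by the degeneracies. Any two free resolutions are simplicially homotopy equivalent over $A$, and any map over $A$ between them is such an equivalence \cite{Q3}. We write $P_\bu(A)$ for the standard functorial free resolution, with $P_0(A)$ the polynomial algebra on the set $A$.

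For a resolution $Q_\bu\to A$ put
$$
\K(Q_\bu)=\ker\big(G(Q_\bu)\to G(A)\big),\qquad \kappa_j(A)=\pi_j\K(P_\bu(A))\quad(j\ge0).
$$
For $n\ge0$, call $A$ \emph{$n$-acyclic} if $G(P_0(A))\to G(A)$ is surjective and $\kappa_j(A)=1$ for $0\le j<n$. Call $A$ \emph{acyclic} if this holds for all $n$. Theorem \ref{MAIN}(b) says that $R[M^\cc]$ is acyclic.

All these constructions commute with filtered colimits. A polynomial algebra is its own free resolution, so filtered colimits of polynomial algebras are acyclic.

\begin{lemma}\label{compare}
Let $Q_\bu\to A$ be a resolution. There are maps $\kappa_j(A)\to\pi_j\K(Q_\bu)$, natural in the resolution. If all $Q_i$ are $n$-acyclic, these maps are bijective for $j<n$ and surjective for $j=n$. If $A$ is $0$-acyclic then all $G(Q_i)\to G(A)$ are surjective.
\end{lemma}

\begin{proof}
The diagonal $D_\bu$ of the bisimplicial algebra $P_\bu(Q_\bu)$ is a free resolution of $A$. So $D_\bu\to P_\bu(A)$ identifies $\pi_j\K(D_\bu)$ with $\kappa_j(A)$, and $D_\bu\to Q_\bu$ gives the required maps.

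If the $Q_i$ are $n$-acyclic then $\K(D_\bu)\to\K(Q_\bu)$ is surjective. Its kernel is the diagonal of $i\mapsto\K(P_\bu(Q_i))$. The diagonal of a bisimplicial group with $(n-1)$-connected levels is $(n-1)$-connected, so the second assertion follows from the long exact homotopy sequence.

The last assertion holds because $P_0(A)\to A$ lifts to every $Q_i$.
\end{proof}

\section{Monoids and cones}\label{monoids}

We refer to \cite[Chapters 1, 2]{BG} for the generalities. Monoids are commutative, cancellative and torsion free. They are written additively, except inside monoid rings. A monoid is \emph{positive} if it has no nontrivial units, and \emph{affine} if it is finitely generated. A \emph{face} of $M$ is a submonoid $F$ such that $a+b\in F$ implies $a,b\in F$. Killing the monomials outside a face $F$ gives a retraction $R[M]\to R[F]$.

Let $M$ be affine and positive, with $\gp(M)=\ZZ^r$. Choose a linear form $\deg$ which is integral on $\ZZ^r$ and positive on $M\setminus\{0\}$. We use the following notation:

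\smallskip$\centerdot$ $\Phi(M)=\RR_+M\cap\{\deg=1\}$, a rational polytope;

\smallskip$\centerdot$ $M|Q=M\cap\RR_+Q$ for $Q\subset\Phi(M)$ convex;

\smallskip$\centerdot$ $\bar M=\RR_+M\cap\ZZ^r$, the normalization of $M$;

\smallskip$\centerdot$ $M_*$, the submonoid consisting of $0$ and the elements of $M$ interior to $\RR_+M$.

\smallskip
For constant sequences $\cc$ the next lemma is due to Gubeladze; see \cite[\S3.3]{G4}.

\begin{lemma}\label{simplicial}
\emph{(a)} For $M$ affine and positive, $(M_*)^\cc=(\bar M_*)^\cc$.

\emph{(b)} Let $\sigma\subset\RR^r$ be the interior of an $r$-dimensional simplicial cone, and $N=(\sigma\cap\ZZ^r)\cup\{0\}$. Then $N^\cc$ is a filtered union of free monoids.
\end{lemma}

\begin{proof}
(a) There is $m_0\in M$ with $m_0+\bar M\subset M$. If $x\in\bar M$ is interior then $jx-m_0\in\bar M$ for all large $j$, so $jx\in M_*$.

(b) We may assume $r\ge2$. We must put a given finite set $S\subset N^\cc$ into a finitely generated free submonoid. Dropping the first terms of $\cc$ and rescaling, we may assume $S\subset N$.

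Choose a real basis $v_1,\ldots,v_r\in\sigma$ of determinant $1$ whose cone contains $S\setminus\{0\}$ in its interior. It arises from the standard basis by finitely many operations $u_a\mapsto u_a+\lambda u_b$ with $\lambda\in\RR$. We imitate each operation in turn. First divide $u_b$ by the product of a long block of the next unused terms of $\cc$. Then add a suitable integral multiple of the new $u_b$ to $u_a$.

The rays of the resulting basis $u_1,\ldots,u_r$ can be made as close to those of the $v_i$ as we wish. The lattice it generates contains $\ZZ^r$ and lies in $\ZZ^r/(c_1\cdots c_j)$ for some $j$. Hence $S\subset\bigoplus_i\ZZ_+u_i\subset N^\cc$.
\end{proof}

A \emph{pyramidal cut} of a rational polytope $P$ is a polytope $P\cap\{\ell\le0\}$, where $\ell$ is a rational affine function which is positive at exactly one vertex of $P$ and negative at some vertex.

\begin{lemma}[{\cite{G1}, \cite[Lemma 5.1]{G4}}]\label{admissible}
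Let $P$ be a rational polytope and $U\subset P$ a nonempty open subset. There are rational polytopes $P=P_0,P_1,\ldots,P_e$ in $P$, all of dimension $\dim P$, such that $P_e\subset U$ and each $P_{j+1}$ either contains $P_j$ or is a pyramidal cut of $P_j$.
\end{lemma}

We also need resolutions of monoids. Consider the category of positive monoids, with the homomorphisms that send nonzero elements to nonzero elements. The functor $M\mapsto M\setminus\{0\}$ to sets has the free monoid functor as its left adjoint. This adjunction yields an augmented simplicial monoid
$$
L_\bu(M)\to M
$$
with all $L_j(M)$ free. On the underlying sets it has an extra degeneracy. So its fibre over each $m\in M$ is a contractible simplicial set. Consequently:
\begin{equation}\label{res}
\parbox{0.85\textwidth}{if $N\subset M$ is a submonoid and $L_\bu^N\subset L_\bu(M)$ is its preimage, then $R[(L_\bu^N)^\cc]\to R[N^\cc]$ is a resolution.}
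\end{equation}
The monoids $L_j^N$ are positive, but in general not free.

\section{Separation}\label{separation}

Let $N$ be a positive monoid. Let $\deg,\ell:N\to\QQ$ be homomorphisms with $\deg>0$ on $N\setminus\{0\}$, and let $\epsilon>0$ be rational. Define two overlapping halves of $N$ by
\begin{equation}\label{halves}
\begin{aligned}
N^+&=\{m\in N\ |\ \ell(m)\ge-\epsilon\deg m\},\\
N^-&=\{m\in N\ |\ \ell(m)\le\epsilon\deg m\}.
\end{aligned}
\end{equation}

\begin{theorem}\label{SEP}
If $N$ is normal then, for every ring $R$,
$$
G(R[N])=G(R[N^+])\cdot G(R[N^-]).
$$
\end{theorem}

The proof is postponed to Section \ref{sepproof}.

\begin{remark}
In \cite[Theorem 6.1]{G4} the given matrix and the first factor are elementary, and this forces one to extract roots of monomials. Theorem \ref{SEP} makes no claim about elementary matrices, and it needs no roots.
\end{remark}

There is a second, much simpler factorization. For a face $F$ of $N$,
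\begin{equation}\label{facesplit}
G(R[N])=G(R[F])\cdot G(R[(N\setminus F)\cup\{0\}]).
\end{equation}
Indeed, if $\rho$ is the retraction onto $R[F]$, then $\rho(g)^{-1}g$ is congruent to $1$ modulo the span of $N\setminus F$.

We call a pair of submonoids $N',N''\subset N$ \emph{separating} if it is of one of two types:

\smallskip$\centerdot$ type I: $N'$ is a face and $N''=(N\setminus N')\cup\{0\}$;

\smallskip$\centerdot$ type II: $(N',N'')=(N^+,N^-)$ as in (\ref{halves}).

\smallskip
The preimage of a separating pair under $L_j(N)\to N$ is a separating pair of the same type, because nonzero elements go to nonzero elements.

\section{Separation implies nilpotence}\label{induction}

Fix $R$ and $\cc$, and write $A(M)=R[M^\cc]$. We prove by induction on $n\ge0$ the statement
$$
(\mathrm H_n)\qquad A(M)\text{ is $n$-acyclic for every positive monoid }M.
$$
To treat the initial step together with the others, put
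$$
\kappa_{-1}(M)=G(A(M)),\qquad\kappa_n(M)=\kappa_n(A(M))\quad(n\ge0).
$$
In Sections \ref{step}--\ref{thin} we fix $n\ge-1$. If $n\ge0$, we assume $(\mathrm H_n)$.

\subsection{The inductive step}\label{step}

\begin{proposition}\label{split}
Let $N',N''\subset N$ be a separating pair. If $n=-1$ and the pair has type II, assume that $N$ is normal. Then $\kappa_n(N)$ is the product of the images of $\kappa_n(N')$ and $\kappa_n(N'')$.
\end{proposition}

\begin{proof}
For $n=-1$ this follows from Theorem \ref{SEP} and (\ref{facesplit}) by passing to the limit over dilations.

Let $n\ge0$ and put $N^0=N'\cap N''$. Apply (\ref{res}) to the submonoids $N,N',N'',N^0$ of $N$. We get resolutions $Q_\bu,Q'_\bu,Q''_\bu,Q^0_\bu$ of the corresponding rings, with $Q^0_\bu=Q'_\bu\cap Q''_\bu$. Denote the associated kernels by $\K,\K',\K'',\K^0$.

The $Q_j$ are filtered colimits of polynomial algebras, hence acyclic. The terms of the other three resolutions are $n$-acyclic by $(\mathrm H_n)$, and so is $A(N^0)$. Lemma \ref{compare} therefore gives:
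\begin{itemize}
\item[(i)] $\kappa_n(N)=\pi_n\K$;
\item[(ii)] $\kappa_n(N')\to\pi_n\K'$ and $\kappa_n(N'')\to\pi_n\K''$ are surjective;
\item[(iii)] $\K^0$ is $(n-1)$-connected, and all $G(Q_j^0)\to G(A(N^0))$ are surjective.
\end{itemize}

Free monoids are normal. So Theorem \ref{SEP} and (\ref{facesplit}), applied to $L_j(N)$, give
$$
G(Q_j)=G(Q_j')\,G(Q_j'')\qquad\text{for all }j.
$$
Let $x\in\K_j$, and write $x=x'x''$ accordingly. The images of $x'$ and $(x'')^{-1}$ in $G(A(N))$ coincide, so they lie in $G(A(N'))\cap G(A(N''))=G(A(N^0))$. By (iii) this element lifts to some $y\in G(Q^0_j)$. Then
$$
x=(x'y^{-1})(yx'')\in\K'_j\K''_j.
$$

Thus the multiplication map $\K'\times\K''\to\K$ is surjective. Since $\K'\cap\K''=\K^0$, it is the quotient map for the free action $(a,b)\cdot y=(ay,y^{-1}b)$ of $\K^0$. It is therefore a Kan fibration with fibre $\K^0$. By (iii), the map $\pi_n\K'\times\pi_n\K''\to\pi_n\K$ is surjective. Now use (i), (ii) and naturality.
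\end{proof}

\subsection{Reduction to interior monoids}

\begin{lemma}\label{interior}
Let $M$ be affine and positive. Then $\kappa_n(M)$ is generated by the images of the groups $\kappa_n(F_*)$, where $F$ runs over the faces of $M$.
\end{lemma}

\begin{proof}
Order the nonzero faces $F_1,\ldots,F_e=M$ so that their ranks do not decrease. Put $M_i=\bigcup_{j\ge i}(F_j)_*$ and $M_{e+1}=0$. These are submonoids, and $M_1=M$. Moreover, $(F_i)_*=F_i\cap M_i$ is a face of $M_i$, and $(F_i)_*,M_{i+1}\subset M_i$ is a separating pair of type I. Apply Proposition \ref{split} for $i=1,\ldots,e$.
\end{proof}

\subsection{Thin cones}\label{thin}

\begin{lemma}\label{thinlemma}
Let $M$ be affine, positive and normal. Then $\kappa_n(M_*)$ is generated by the images of the groups $\kappa_n(N)$, where $N\subset M_*$ runs over the submonoids such that $N^\cc$ is a filtered union of free monoids.
\end{lemma}

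\begin{proof}
We may assume $\gp(M)=\ZZ^r$ with $r\ge2$. Any element of $\kappa_n(M_*)$ comes from $\kappa_n(M|Q)$ for some rational polytope $Q$ in the interior of $\Phi(M)$. By compactness there is $\delta>0$ with the following property: every subset of $Q$ of diameter $<\delta$ lies in the interior of a rational simplex $\Delta\subset\Phi(M)$ of full dimension.

Let $Q'\subset Q$ be a rational polytope on which the $i$th coordinate $x_i$ ranges over an interval with midpoint $a$ and length $w>0$. The monoid $M|Q'$ is normal. Take $\ell=x_i-a\deg$ and $\epsilon=w/4$ in (\ref{halves}). The two halves are the monoids of two rational subpolytopes of $Q'$, on each of which $x_i$ ranges over an interval of length $3w/4$.

Starting with $Q$ and applying Proposition \ref{split} finitely many times, we write our element as a product of elements coming from polytopes of diameter $<\delta$. Each factor comes from some monoid $(M|\Delta)_*$, and Lemma \ref{simplicial}(b) applies to these monoids.
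\end{proof}

\subsection{Proof of Theorem \ref{MAIN}}
By passing to filtered colimits we may assume that $M$ is affine. By Lemma \ref{simplicial}(a) we have $A(F_*)=A(\bar F_*)$ for each face $F$. So Lemmas \ref{interior} and \ref{thinlemma} show that $\kappa_n(M)$ is generated by the images of groups $\kappa_n(N)$, where $N^\cc\subset M^\cc$ is a filtered union of free monoids.

For $n=-1$ this is part (a). It implies $(\mathrm H_0)$, because a map from a polynomial algebra to $A(M)$ lifts to $P_0(A(M))$.

For $n\ge0$ the rings $A(N)$ are acyclic, so $\kappa_n(M)=1$. Thus $(\mathrm H_n)$ implies $(\mathrm H_{n+1})$, and part (b) follows. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{homology}]
Let $Q_\bu=A(L_\bu(M))$. By Theorem \ref{MAIN} and Lemma \ref{compare}, the map $G(Q_\bu)\to G(A)$ is a weak equivalence. So $BG(A)$ is the realization of $j\mapsto BG(Q_j)$, and likewise for $G'$.

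In (b), the relative homology of $BG(Q_j)\to BG'(Q_j)$ vanishes in degrees $\le q$ for every $j$. By the spectral sequence of a simplicial space, so does that of $BG(A)\to BG'(A)$.

In (a), the same argument shows that $H_i(G(R))\to H_i(G(A))$ is surjective for $i\le q$. It is injective because $R$ is a retract of $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Ktheory}]
Write $P_\bu=P_\bu(A)$.

(a) Theorem \ref{MAIN} for the groups $\GL_r$ shows that $B\GL(A)$ is the realization of $B\GL(P_\bu)$. By Quillen's homotopy invariance \cite{Q1}, each $B\GL(R)\to B\GL(P_j)$ is a homology equivalence. Hence $B\GL(R)^+\to B\GL(A)^+$ is a homology equivalence between connected $H$-spaces. So it is a homotopy equivalence.

(b) In both cases Stavrova proved that $G(B)=G(R)\E(B)$ for all polynomial $R$-algebras $B$; see \cite{St1} and \cite{St2}, respectively. Take $B=P_0$ and use the surjectivity of $G(P_0)\to G(A)$.

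(c) Let $G$ be the simply connected Chevalley group of type $\Psi$, so that $K_2(\Psi,-)$ is the kernel of $\St(\Psi,-)\to G(-)$. Lift $x\in K_2(\Psi,A)$ to $\tilde x\in\St(\Psi,P_0)$, and let $g\in G(P_0)$ be the image of $\tilde x$.

Since $\pi_0G(P_\bu)=G(A)$, we have $g=d_0(h)d_1(h)^{-1}$ for some $h\in G(P_1)=\E(P_1)G(R)$. The factor from $G(R)$ cancels, so we may assume that $h$ lifts to $\tilde h\in\St(\Psi,P_1)$. Then $\tilde x\,d_1(\tilde h)d_0(\tilde h)^{-1}$ belongs to $K_2(\Psi,P_0)$ and maps to $x$.

By the theorem of Lavrenov, Sinchuk and Voronetsky \cite{LSV}, $K_2(\Psi,P_0)=K_2(\Psi,R)$ under our hypotheses. So $K_2(\Psi,R)\to K_2(\Psi,A)$ is surjective. It is injective because $R$ is a retract of $A$.
\end{proof}

\section{Pyramidal descent for torsors}\label{descent}

In this section rings are noetherian. The obstruction to separation will be a torsor of the following kind.

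\begin{proposition}\label{torus}
Let $M$ be an affine positive normal monoid. A torsor over $R[M]$ which becomes trivial over $R[\gp(M)]$ is trivial.
\end{proposition}

The proof follows the plan of Gubeladze's solution of Anderson's conjecture \cite{G1}. Lemma \ref{cut} plays the role of Roberts' form of the Horrocks theorem in \cite{Sw}.

\subsection{Unions of faces}

\begin{lemma}\label{faces}
Let $F_1,\ldots,F_e$ be faces of an affine positive monoid $N$. Let $Z\subset\Spec R[N]$ be defined by the monomials outside $\bigcup F_i$.
\begin{itemize}
\item[(a)] The restriction map $G(R[N])\to G(Z)$ is surjective.
\item[(b)] A torsor over $Z$ which is trivial over every $R[F_i]$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\rho_i$ be the retraction of $\O(Z)$ onto $R[F_i]$. These endomorphisms commute, are jointly injective, and factor through $R[N]\to\O(Z)$. Given $g\in G(Z)$, replace $g$ by $g\rho_i(g)^{-1}$ for $i=1,\ldots,e$ in turn. Each step multiplies $g$ by a liftable element, achieves $\rho_i(g)=1$, and preserves the earlier equalities. At the end $g=1$.

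(b) We use induction on $e$. The scheme $Z$ is obtained by gluing $\Spec R[F_e]$ to the union of the other faces, along a union of faces of $F_e$. Apply Milnor patching, and (a) for the monoid $F_e$.
\end{proof}

\subsection{Cutting off a vertex}
Let $N$ be an affine positive normal monoid with $\gp(N)=\ZZ^r$. Let $\ell$ be an integral linear form which is positive on exactly one extremal ray of $N$ and negative on at least one. We denote:

\smallskip$\centerdot$ by $t$ the generator of $N$ on the positive ray;

\smallskip$\centerdot$ by $L$ the monoid $\{m\in N\ |\ \ell(m)\le0\}$;

\smallskip$\centerdot$ by $F_1,\ldots,F_e$ the faces of $N$ which contain $t$ and on which $\ell\ge0$.

\smallskip
The $F_i$ are proper faces. Furthermore, $N_t:=N+\ZZ t=\ZZ t\oplus N'$ for an affine positive normal monoid $N'$ of rank $r-1$. The faces of $N$ containing $t$ correspond to the faces of $N'$.

\begin{lemma}\label{cut}
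A torsor $E$ over $R[N]$ which is trivial over $R[N_t]$ and over all $R[F_i]$ is the pullback of a torsor over $R[L]$.
\end{lemma}

\begin{proof}
\emph{Step 1: a compactification.} Put $N_\infty=\{m\in N_t\ |\ \ell(m)\le0\}$. The extremal generators of $N$ other than $t$ lie in $L$. An element of $N_t$ is a nonnegative real combination of these plus a real multiple of $t$. If this multiple is nonnegative, the element lies in $N$ by normality. Otherwise it lies in $N_\infty$. Hence
\begin{equation}\label{cech}
N_t=N\cup N_\infty,\qquad L=N\cap N_\infty .
\end{equation}
We also see that the cones of $N$ and $N_\infty$ are generated by $L$ together with $t$ and $-t$, respectively.

Let $X,X_\infty,X_t,X_0$ be the spectra of the $R$-algebras of $N,N_\infty,N_t,L$. Glue $X$ and $X_\infty$ along $X_t$ to a toric scheme $\bar X$, and let $p:\bar X\to X_0$ be the natural map. A linear form which is nonnegative on $L$ is nonnegative on $N$ or on $N_\infty$, according to its sign at $t$. So $p$ is proper, by the toric criterion. By (\ref{cech}), $p_*\O=\O$.

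\smallskip\emph{Step 2: extending the torsor.} Let $Z\subset X$ be the union of the faces $F_i$. By Lemma \ref{faces}(b), $E$ has a section $\sigma$ over $Z$. By Lemma \ref{faces}(a) for $N'$ over $R[t,t^{-1}]$, we can choose a section $\tau$ of $E$ over $X_t$ which agrees with $\sigma$ on $Z\cap X_t$. Use $\tau$ to glue $E$ with the trivial torsor over $X_\infty$. We get a torsor $\bar E$ over $\bar X$.

Choose integral linear forms $\omega_i\ge0$ on $N$ which vanish on $N$ exactly along $F_i$. Note that $\omega_i(t)=0$. So, for each $j\ge0$, the monomials $m$ with $\omega_i(m)\ge j$ for all $i$ span an ideal sheaf $\J_j$ on $\bar X$. We have $\J_1\J_j\subset\J_{j+1}$ and $V(\J_1)\cap X=Z$. The sections $\sigma$ and $\tau$ glue to a section of $\bar E$ over $V(\J_1)$.

\smallskip\emph{Step 3: thickenings.} By (\ref{cech}), every monomial of $\J_j(X_t)$ belongs to $\J_j(X)$ or to $\J_j(X_\infty)$. So $H^1(\bar X,\J_j)=0$. Since $\bar X$ is covered by two affine opens, also $H^1(\bar X,\J_j/\J_{j+1})=0$.

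As $G$ is smooth, the obstruction to lifting our section from $V(\J_j)$ to $V(\J_{j+1})$ lies in $H^1(\bar X,\Lie(G)\otimes_k\J_j/\J_{j+1})$. This group vanishes, because $\Lie(G)$ is a projective $k$-module. We obtain compatible sections over all $V(\J_j)$.

Every power of $\J_1$ contains some $\J_j$. Indeed, on either chart the pairs $(m,j)$ with $0\le j\le\min_i\omega_i(m)$ form a finitely generated monoid, by Gordan's lemma. Thus $\bar E$ has compatible sections over all infinitesimal neighborhoods of $V(\J_1)$.

\smallskip\emph{Step 4: the fibres of $p$.} Let $y\in X_0$. The fibre $p^{-1}(y)$ is connected, because $p_*\O=\O$. If it is finite then $p$ is an isomorphism over a neighborhood of $y$. We claim that otherwise it lies in $V(\J_1)$.

Let $Y$ be an irreducible component of such a fibre. It is proper and of positive dimension, so it lies neither in $X$ nor in $X_\infty$. Hence its generic point $\eta$ lies in $X_t$. The monomials of $N$ not vanishing at $\eta$ form a face $F$ containing $t$.

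Suppose $m\in F$ and $\ell(m)<0$. Then $m\in L$, so $m$ vanishes nowhere on $Y$. For large $j$ we have $tm^j\in L$, and $t^{-1}\cdot tm^j=m^j$. So $t^{-1}$ vanishes nowhere on $Y\cap X_\infty$. This gives $Y\subset X$, a contradiction. Therefore $F$ is one of the $F_i$, and $\eta\in Z$. The claim follows.

\smallskip\emph{Step 5: descent.} Let $\hat\O_y$ be the completed local ring of $X_0$ at $y$. If $p^{-1}(y)\subset V(\J_1)$, then Step 3 gives a formal section of $\bar E$ along the fibre. By Grothendieck's existence theorem \cite[5.4.1]{EGA}, $\bar E$ is then trivial over $\bar X\times_{X_0}\Spec\hat\O_y$. So for every $y$, after base change to $\hat\O_y$, the torsor $\bar E$ is the pullback of a torsor $E_y$ over $\hat\O_y$.

Put $E_0=\Spec\Gamma(\bar E,\O)$, an affine $X_0$-scheme with an action of $G$. Flat base change and $p_*\O=\O$ identify its base change to $\hat\O_y$ with $E_y$. Faithful flatness of $E_0\to X_0$, and bijectivity of $E_0\times_kG\to E_0\times_{X_0}E_0$, can be checked over the rings $\hat\O_y$. So $E_0$ is a torsor. The natural map $\bar E\to p^*E_0$ is a map of torsors, hence an isomorphism. Now restrict to $X$.
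\end{proof}

\subsection{Proof of Proposition \ref{torus}}
If $M$ is free, apply Theorem \ref{Horrocks} to one variable at a time. This covers rank $\le1$. In general we use induction on the rank $r$, for all $R$ simultaneously.

Let $N$ be as in Lemma \ref{cut}, of rank $r$, and let $E$ be a torsor over $R[N]$ which is trivial over $R[\ZZ^r]$. By induction, $E$ is trivial over $R[N_t]=R[t,t^{-1}][N']$. Since $t\in F_i$, it is then trivial over $R[\gp(F_i)]$. By induction again, it is trivial over $R[F_i]$. So Lemma \ref{cut} shows that $E$ comes from a torsor over $R[L]$. The latter is again trivial over $R[\ZZ^r]$, because $\gp(L)=\ZZ^r$.

Now choose a simplex $\Delta\subset\Phi(M)$ whose cone is spanned by a basis of $\gp(M)$. Apply Lemma \ref{admissible} to $\Phi(M)$ and the interior of $\Delta$. By the previous paragraph and induction on $j$, the given torsor comes from a torsor over $R[M|P_j]$ which is trivial over $R[\gp(M)]$. In the end it comes from such a torsor over the polynomial ring $R[M|\Delta]$. Hence it is trivial. \qed

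\section{Proof of Theorem \ref{SEP}}\label{sepproof}

\subsection{Conventions}
An element $g\in G(R[N])$ is defined over a finitely generated $k$-subalgebra of $R$ and an affine normal submonoid of $N$. So we may assume that $R$ is noetherian and $N$ is affine. After rescaling $\deg$, $\ell$ and $\epsilon$, we may assume that $\deg$ and $\ell$ are integer valued. Multiplying $g$ by an element of $G(R)$, we may assume that its constant term is $1$.

We use the following notation:

\smallskip$\centerdot$ $B=R[N]$, $B^\pm=R[N^\pm]$ and $B^0=R[N^0]$, where $N^0=N^+\cap N^-$;

\smallskip$\centerdot$ $\hat B=R[[N]]$ is the ring of formal series, that is, the completion of $B$ with respect to $\deg$;

\smallskip$\centerdot$ subscripts, as in $B_j$, $B_{\ge0}$ and $\hat B_{<0}$, refer to the values of $\ell$ on the monomials that are allowed;

\smallskip$\centerdot$ $\mm\subset B_0$ is the ideal of elements with zero constant term, and $S=1+\mm$.

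\smallskip
The elements of $S$ are invertible in $\hat B_0$, so $S^{-1}B\subset\hat B$. The ring $B_0$ is noetherian, and each $B_j$ is a finite graded $B_0$-module. So $\hat B_0$ is the $\mm$-adic completion of $B_0$, and $\hat B_j=B_j\otimes_{B_0}\hat B_0$. The map $S^{-1}B_0\to\hat B_0$ is faithfully flat.

\subsection{Birkhoff factorization}

\begin{lemma}\label{Birkhoff}
We have $g=g_+g_-$ with $g_+\in G(S^{-1}B_{\ge0})$ and $g_-\in G(S^{-1}B_{\le0})$.
\end{lemma}

\begin{proof}
We first factor $g$ formally, with $g_+\in G(\hat B_{\ge0})$ and $g_-\in G(R\oplus\hat B_{<0})$ both having constant term $1$. Suppose this has been done modulo the monomials with $\deg\ge d$, where $d\ge1$. Modulo the monomials with $\deg>d$, the error is an element of $\Lie(G)\otimes_kB^{(d)}$, where $B^{(d)}$ is the span of the monomials with $\deg=d$. Such elements commute, modulo $\deg>d$, with all elements of constant term $1$. Split the error into its parts with $\ell\ge0$ and with $\ell<0$. By smoothness of $G$, these parts lift to the two groups above, and we absorb them into $g_+$ and $g_-$. The process converges.

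It remains to show that the factors are algebraic. Put $h=g_+^{-1}=g_-g^{-1}$. The first expression shows that $\ell\ge0$ on the monomials of $h$. The second shows that $\ell\le D$ on them, where $D\ge0$ bounds $\ell$ on the monomials of $g$ and $g^{-1}$.

Consider the map of finite $B_0$-modules
$$
\Theta:\operatorname{Mat}_\nu(B_{[0,D]})\to\operatorname{Mat}_\nu(B_{[0,2D]}),\qquad u\mapsto(ug)_{\ge0},
$$
where $(-)_{\ge0}$ deletes the monomials with $\ell<0$. Over $\hat B_0$ we have $\Theta(h)=(g_-)_{\ge0}=1$. Moreover, $\Theta$ is injective over $\hat B_0$, because $u$ and $\Theta(u)$ have the same terms of lowest $\deg$.

By faithful flatness, the equation $\Theta(u)=1$ has a solution over $S^{-1}B_0$. By injectivity, this solution is $h$. So $h$ has entries in $S^{-1}B_{\ge0}$. Since $G$ is closed in $\SL_\nu$ and $h\in G(\hat B)$, we get $h\in G(S^{-1}B_{\ge0})$. Finally, $g_-=hg$ has entries in $S^{-1}B\cap\hat B_{\le0}=S^{-1}B_{\le0}$.
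\end{proof}

\subsection{Clearing denominators}
If $\mm=0$ then Lemma \ref{Birkhoff} already proves the theorem. So assume that $\ell(m_0)=0$ for some nonzero $m_0\in N$. For each $m\in N$ we have $m+jm_0\in N^0$ when $j$ is large. Hence $N^0$ is an affine positive normal monoid with $\gp(N^0)=\gp(N)$.

We claim that for every $s\in S$
\begin{equation}\label{analytic}
B^0/sB^0=B^+/sB^+=B^-/sB^-=B/sB.
\end{equation}
Write $s=1-a$. A monomial $m$ is congruent to $a^jm$ modulo $s$. The monomials of $a^jm$ have the same value of $\ell$ as $m$, and they have $\deg\ge j$. So $a^jm\in B^0$ for large $j$. This shows that the natural maps between the rings in (\ref{analytic}) are surjective.

For injectivity, let $b\in B$ and suppose that $sb$ lies in $B^0$, $B^+$ or $B^-$. Since $s^{-1}\in\hat B_0$, the element $b=s^{-1}(sb)$ involves only monomials of that same ring, and so belongs to it. This proves the claim. It also shows that $B\cap B^-_s=B^-$.

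Choose $s\in S$ such that $g_+\in G(B^+_s)$ and $g_-\in G(B^-_s)$. By (\ref{analytic}) for the powers of $s$, the four rings have the same $s$-adic completion $C$. Formal patching along $g_+\in G(C_s)$ defines a torsor $E$ over $B^0$.

The pullback of $E$ to $B$ is trivial, because $g_+\in G(B_s)$. In particular, $E$ is trivial over $R[\gp(N)]=R[\gp(N^0)]$. By Proposition \ref{torus}, $E$ is trivial. Therefore
$$
g_+=uv,\qquad u\in G(C),\quad v\in G(B^0_s).
$$
The element $g_+v^{-1}\in G(B^+_s)$ agrees with $u$ in $G(C_s)$. So it belongs to $G(B^+)$. In the factorization
$$
g=(g_+v^{-1})\cdot(vg_-)
$$
the second factor then lies in $G(B)\cap G(B^-_s)=G(B^-)$. This proves Theorem \ref{SEP}. \qed

\end{document}
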